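# Continuity of topological entropy at transitive partially hyperbolic diffeomorphisms with one-dimensional center

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that topological entropy is $C^1$-continuous at every transitive partially hyperbolic diffeomorphism with one-dimensional center, on a closed manifold of any dimension. No assumption is made on homology, integrability of the center, Lyapunov exponents or genericity. This settles the transitive case of a conjecture of Saghin and Yang. We also prove continuity in several non-transitive situations, and show that any remaining discontinuity would have to come from a measurable saddle-node with two infinite, non-returning center rays.

## 1. Introduction

Let $M$ be a closed connected manifold. Let $\mathrm{PH}_1(M)$ be the $C^1$-open set of $C^1$ diffeomorphisms with a dominated splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles, where $E^s$ is uniformly contracted, $E^u$ is uniformly expanded and $\dim E^c=1$. We write $h(f)$ for topological entropy and $W^s,W^u$ for the strong foliations.

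### Known results

Hua, Saghin and Xia [HSX] assumed that both $W^s$ and $W^u$ stably carry a unique non-trivial homology. They proved that $h$ is then locally constant if $\dim E^c=1$, and $C^\infty$-continuous at $f$ if $\dim E^c=2$. Saghin [Sa] gave a version with hypotheses stated in terms of closed forms.

Without homological hypotheses local constancy fails, even for transitive maps, as the time-$t$ maps of a geodesic flow show. Saghin and Yang [SY] conjectured that continuity survives.

> **Conjecture.** Topological entropy is continuous on $\mathrm{PH}_1(M)$.

Upper semicontinuity is a theorem of Liao, Viana and Yang [LVY]. The difficulty with lower semicontinuity comes from measures with zero center exponent, to which Katok's horseshoe construction does not apply. To my knowledge, the best previous results cover the following systems.

* A $C^1$ neighborhood of the time-one map of an Anosov flow [SY]. That paper also reviews the cases of circle skew products and derived-from-Anosov maps.
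* An open and dense subset of the robustly transitive non-hyperbolic systems whose two strong foliations are robustly minimal (Yang–Zhang [YZ]; see also Díaz–Gelfert–Santiago [DGS]).
* Systems with mostly expanding center and minimal stable foliation (Zhang [Zh]).
* Transitive systems with $\sup_{n\ge0}\|Df^n|_{E^c}\|<\infty$, and dynamically coherent systems with subexponential center growth and an exponential mixing property (Wu [Wu], who allows any center dimension).

### New results

**Theorem A.** *Let $f\in \mathrm{PH}_1(M)$. The function $h:\mathrm{Diff}^1(M)\to\mathbb R$ is continuous at $f$ if any one of the following holds.*

1. *$f$ is topologically transitive.*
2. *The $f$-orbit of every unstable leaf is dense, or the $f$-orbit of every stable leaf is dense.*
3. *$f$ preserves a center foliation, and $\sup_{n\ge0}\operatorname{length}(f^nJ)<\infty$ for each compact arc $J$ in a leaf.*
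4. *$f$ preserves a center foliation that is minimal or has only compact leaves.*

The perturbations of $f$ need not satisfy any of these conditions. Case 2 shows that minimality of one strong foliation suffices by itself. Case 3 includes all discretized Anosov flows [Ma], transitive or not.

**Corollary B.** *Suppose that every point is non-wandering for $f\in\mathrm{PH}_1(M)$, as happens when $f$ preserves volume. If $f$ is accessible, or if $\dim M=3$, then $h$ is $C^1$-continuous at $f$.*

The three-dimensional assertion uses classification theorems, including the preprint [FP2]. Nothing else in the paper depends on them.

Both results follow from a theorem that holds on all of $\mathrm{PH}_1(M)$. Put
$$h_*(f)=\liminf_{g\to f}h(g),$$
where the limit is taken in the $C^1$ topology.

Let $\mathcal C$ be the space of all $C^1$ curves $\gamma:\mathbb R\to M$ such that $\dot\gamma(t)$ is a unit vector of $E^c$ for every $t$. It is compact and metrizable for the topology of $C^1$ convergence on compact sets. Define a homeomorphism $\hat f$ of $\mathcal C$, and increasing homeomorphisms $F^n_\gamma$ of $\mathbb R$ fixing $0$, by
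$$f^n(\gamma(t))=\gamma_n(F^n_\gamma t),\qquad \gamma_n=\hat f^n\gamma .$$
Thus $F^n_\gamma t$ is the signed length of $f^n(\gamma[0,t])$.

By Peano's theorem, $\gamma\mapsto\gamma(0)$ maps $\mathcal C$ onto $M$. Hence every ergodic measure $\mu$ of $f$ is the projection of an ergodic measure $\hat\mu$ of $\hat f$, which we call a *lift*. The *reversal* $\gamma(t)\mapsto\gamma(-t)$ sends lifts to lifts. A measurable function $b:\mathcal C\to\mathbb R$ is an *invariant graph* if $F^1_\gamma b(\gamma)=b(\gamma_1)$ almost everywhere. We often abbreviate $b(\gamma)$ to $b$.

**Theorem C.** *Let $f\in\mathrm{PH}_1(M)$, let $\mu$ be ergodic with $h_\mu(f)>h_*(f)$, and let $\hat\mu$ be any lift. After reversal if necessary, there are invariant graphs $a\le0\le b$ and an invariant set $\mathcal G\subset\mathcal C$ of full measure with the following properties. Set*
$$\mathcal S=\bigcup_{\gamma\in\mathcal G,\ t<a(\gamma)}W^s(\gamma(t)),\qquad 
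\mathcal U=\bigcup_{\gamma\in\mathcal G,\ t>b(\gamma)}W^u(\gamma(t)).$$

(i) *For every $\varepsilon>0$, $F_\gamma^n(b+\varepsilon)\to+\infty$ and $F_\gamma^{-n}(a-\varepsilon)\to-\infty$ in measure as $n\to+\infty$.*

(ii) *For almost every $\gamma$, $\gamma(b,\infty)\not\subset\overline{\mathcal S}$ and $\gamma(-\infty,a)\not\subset\overline{\mathcal U}$. In particular, neither of the invariant sets $\mathcal S,\mathcal U$ is dense.*

(iii) *If $Df$ preserves an orientation of $E^c$, then $\mathcal S\cap\mathcal U=\emptyset$.*

I do not know whether this configuration can occur, so the conjecture is not proved here for all non-transitive maps.

### Method

We construct an open family of unstable discs whose images contain many discs of the same family. This localizes the uniform-growth argument of [SY]. A counting lemma shows that the full entropy of $\mu$ is visible at any bounded distance along typical center curves. It produces the required family unless center arcs escape to infinity.

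If they do escape, there is an attracting side and a repelling side. We then show that a suitable return from one side to the other again produces such a family, for $f$ or for $f^{-1}$. The use of a one-dimensional skew product in place of a center foliation is in the spirit of Crovisier's central models [Cr].

## 2. Local geometry

Fix an adapted metric [Go] and constants $\lambda<1<\kappa$ such that
$$\|Df|_{E^s}\|<\lambda,\qquad \|Df^{-1}|_{E^u}\|<\lambda,\qquad \|Df^{\pm1}\|\le\kappa .$$
Let $d_s,d_u$ be the leafwise distances and $W^s_R(x),W^u_R(x)$ the closed leafwise balls. We use two standard facts.

* Strong leaves are injectively immersed Euclidean spaces, and their compact parts depend continuously, in the $C^1$ topology, on the point and on the diffeomorphism [HPS]. In particular, $d_u$ is continuous on each set $\{d_u\le R\}$, and likewise for $d_s$.
* For a center arc $J$ shorter than a uniform constant, the local stable discs of a uniform size through $J$ form a $C^1$ submanifold tangent to $E^s\oplus E^c$ ([BBI, Proposition 3.4]; see [Ma, §2] for the present setting). We call it a *center-stable plaque*. The same holds with $u$ in place of $s$.

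A *connection* from $z\in M$ to $(\gamma,t)\in\mathcal C\times\mathbb R$ is a pair $(\tau,w)$ with $w\in W^u(z)\cap W^s(\gamma(\tau))$. Its *size* is
$$\max\{d_u(z,w),\ d_s(w,\gamma(\tau)),\ |\tau-t|\}.$$
Its image under $f$ is a connection from $fz$ to $(\gamma_1,F^1_\gamma t)$, whose size is at most $\kappa$ times larger.

In small charts the three bundles are almost constant. Center-stable plaques and unstable discs are therefore graphs of small slope over complementary subspaces. This gives constants $C\ge1$ and $\rho_0,\rho>0$, with $10C\rho\le\rho_0$, for which the following holds.

**(L1)** *There is at most one connection of size $\le\rho_0$ from $z$ to $(\gamma,t)$. If $d(z,\gamma(t))\le2\rho$, it exists, has size at most $C\,d(z,\gamma(t))$, and depends continuously on $(z,\gamma,t)$.*

Write $\tau(z;\gamma,t)$ for its parameter $\tau$. We may decrease $\rho$ without changing $C$. Every statement in this section has a dual with $s$ and $u$ exchanged, and we write $\tau^*$ for the dual parameter.

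Two unit center vectors at nearby points are *aligned* if they belong to the same local continuous unit section of $E^c$.

**(L2)** *Let $c,\gamma\in\mathcal C$. Suppose that $d(c(0),\gamma(t))\le\rho/(10C)$ and that $\dot c(0)$ and $\dot\gamma(t)$ are aligned. Then $\theta\mapsto\tau(c(\theta);\gamma,t)$ is strictly increasing on $[-\rho,\rho]$, and its value at $\rho$ exceeds $t+\rho/4$.*

*Proof.* Put $d_0=d(c(0),\gamma(t))$. If $\rho$ is small, continuity of $E^c$ gives $d(c(\theta),\gamma(t+\theta))\le2d_0+|\theta|/(2C)$. By (L1),
$$|\tau(c(\theta);\gamma,t)-t-\theta|\le\rho/5+|\theta|/2 .$$
The function is continuous, and it is injective by uniqueness in the dual of (L1). The estimate at $\theta=\pm\rho$ gives both conclusions. ∎

The next statement replaces unique integrability of $E^c$ in our arguments.

**(L3)** *Suppose that $d(z,\gamma(t))\le\rho/(10C)$ and $\tau(z;\gamma,t)>t$. Then $\tau(z;c,0)>0$ for every $c\in\mathcal C$ such that $\dot c(0)$ is close enough to $\dot\gamma(t)$ in $TM$.*

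*Proof.* By continuity and compactness of $\mathcal C$, it suffices to treat the case $\dot c(0)=\dot\gamma(t)$. The equations $\tau(x;\gamma,t)=t$ and $\tau(x;c,0)=0$ are then equivalent: both say that $W^u_{\rho_0}(x)$ meets $W^s_{\rho_0}(\gamma(t))$.

Let $(\tau_0,w)$ be the connection from $z$ given by (L1). Join $z$ to $w$, and then $w$ to $\gamma(\tau_0)$, by shortest leafwise paths. Along these paths $\tau(\cdot;\gamma,t)=\tau_0\ne t$, so $\tau(\cdot;c,0)$ does not vanish. It is positive at $\gamma(\tau_0)$, by (L2) with the two curves interchanged. Hence it is positive at $z$. ∎

**(L4)** *Any intersection $y\in W^u(z)\cap W^s(\gamma(t))$ persists under small changes of $(z,\gamma)$. The point $y$, the parameter $t$, and leafwise paths from $y$ to $z$ and to $\gamma(t)$ can be chosen to vary continuously.*

*Proof.* Apply a positive iterate to make the stable path short. Move the unstable path continuously with $z$, apply (L1) at its endpoint, and iterate back. ∎

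## 3. A lower bound that survives perturbation

The first lemma is a localized, variable-time form of an argument in [SY].

**Lemma 1.** *Let $U\subset M$ be open and nonempty, and let $R,\alpha>0$. Suppose that for each $z\in\overline U$ there are arbitrarily large $n$ such that $U\cap f^nW^u_R(z)$ contains at least $e^{\alpha n}$ points at mutual $d_u$-distance greater than $6R$. Then $h_*(f)\ge\alpha$.*

*Proof.* For each $z$, choose such an $n$ with $\lambda^n\le1/3$. For $(g,z')$ close to $(f,z)$, the set $U\cap g^nW^u_{g,2R}(z')$ still contains at least $e^{\alpha n}$ points $p_i$ at mutual leafwise distance greater than $6R$. Write $D(x)=W^u_{g,3R}(x)$. The discs $D(p_i)$ are disjoint and contained in $g^nD(z')$.

By compactness of $\overline U$, this holds for all $z'\in\overline U$ and all $g$ in one neighborhood of $f$, with times $n$ bounded by some $N$. Fix such a $g$ and put $V_k=\inf_{z\in\overline U}\operatorname{vol}(g^kD(z))>0$. Then
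$$V_k\ge\min_{1\le n\le N}e^{\alpha n}V_{k-n}\qquad(k\ge N).$$
By induction, $V_k\ge\mathrm{const}\cdot e^{\alpha k}$. Topological entropy is at least the exponential volume growth of any unstable disc [HSX, Lemma 3.1]. Thus $h(g)\ge\alpha$. ∎

From now on, fix an ergodic measure $\mu$ and a lift $\hat\mu$. In the next lemma, center lengths are bounded only at times $0$ and $n$.

**Lemma 2 (counting).** *Let $z\in M$, $R,L,q>0$ and $\alpha<h_\mu(f)$. The following holds for all large $n$. Suppose that $\hat\mu(A)\ge q$, and that for each $\gamma\in A$ we are given $t_\gamma$ and $y_\gamma$ with*
$$y_\gamma\in W^u(z)\cap W^s_L(\gamma(t_\gamma)),\qquad |t_\gamma|\le L,\qquad|F^n_\gamma t_\gamma|\le L .$$
*Then at least $e^{\alpha n}$ of the points $f^ny_\gamma$ are at mutual $d_u$-distance greater than $6R$.*

*Proof.* **Preparation.** Write $H=h_\mu(f)$ and $\chi=\int\log\|Df|_{E^c}\|\,d\mu$. Choose $\varepsilon>0$ with $\alpha<H-4\varepsilon$. Let $d_n(x,y)=\max_{0\le j\le n}d(f^jx,f^jy)$, with balls $B_n(x,r)$. Let $X_n$ be the set of $x$ such that
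$$\mu(B_n(x,r))\le e^{-n(H-\varepsilon)},\qquad 
\max_{0\le j\le n}\bigl|\log\|Df^j|_{E^c(x)}\|-j\chi\bigr|\le\varepsilon n. \tag{1}$$

By the Brin–Katok local entropy formula [BK] and Birkhoff's theorem, we can fix a small $r>0$ such that $\mu(X_n)>1-q/2$ for all large $n$. We also require that $\log\|Df^{\pm1}|_{E^c}\|$ vary by at most $\varepsilon$ between points at distance at most $r$. Fix $\eta>0$ with $10C\kappa\eta<\min(r,\rho)$.

Choose $k$ with $\lambda^kL\le\eta$. Apply $f^k$ to all the data, and replace $n$ by $n-k$ and $L$ by $\kappa^kL$. This changes the desired bound only by a constant factor, so we may assume that
$$d_s(y_\gamma,\gamma(t_\gamma))\le\eta .$$
Discard the curves with $\gamma(0)\notin X_n$. The remaining set, still called $A$, has measure at least $q/2$.

Let $N$ be the largest number of points $f^ny_\gamma$ at mutual $d_u$-distance greater than $6R$. All the points $f^ny_\gamma$ lie in $N$ unstable balls of radius $6R$. By compactness of $\mathcal C$, we can split $A$ into at most $C_1N$ classes, with $C_1$ independent of $n$, such that any two curves $\gamma,\beta$ in one class satisfy
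$$d_u(f^ny_\gamma,f^ny_\beta)\le\eta,\qquad|t_\gamma-t_\beta|\le\eta,\qquad|F^n_\gamma t_\gamma-F^n_\beta t_\beta|\le\eta, \tag{2}$$
$$d(\gamma(\theta),\beta(\theta))\le\eta,\qquad d(\gamma_n(\theta),\beta_n(\theta))\le\eta\qquad(|\theta|\le L). \tag{3}$$
Fix a class and a curve $\beta$ in it.

**Step 1: transporting closeness to the base points.** We claim that for each $\gamma$ in the class there is $\sigma_\gamma\in\mathbb R$ with
$$|\sigma_\gamma|\le C\eta,\qquad|F^n_\beta\sigma_\gamma|\le C\eta,\qquad d_n(\gamma(0),\beta(\sigma_\gamma))\le2C\eta. \tag{4}$$

For $\theta$ between $0$ and $t_\gamma$, let $(\tau(\theta),w(\theta))$ be the connection from $\gamma(\theta)$ to $(\beta,\theta)$ given by (L1). Its size is at most $C\eta$. Regard its $f^n$-image as a connection from $\gamma_n(F^n_\gamma\theta)$ to $(\beta_n,F^n_\gamma\theta)$, and let $D(\theta)$ be the size of that connection. The function $D$ is continuous. Since $|F^n_\gamma\theta|\le L$, (3) and (L1) give
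$$D(\theta)\le\rho_0\ \Longrightarrow\ D(\theta)\le C\eta. \tag{5}$$

By (2) and the bound on the stable distances,
$$d_n(\gamma(t_\gamma),\beta(t_\beta))\le3\eta .$$
Regard $(\tau(t_\gamma),w(t_\gamma))$ as a connection to $(\beta,t_\beta)$. Its size is then at most $3C\eta$, and the same holds for its first $n$ images. Indeed, if one image has size at most $3C\eta$, the next has size at most $3C\kappa\eta<\rho_0$, and (L1) improves this to $3C\eta$.

Using (2) again, we get $D(t_\gamma)\le(3C+1)\eta<\rho_0$. Continuity and (5) now give $D(0)\le C\eta$. Since $f^{-1}$ contracts $d_u$ and $f$ contracts $d_s$, the number $\sigma_\gamma=\tau(0)$ satisfies (4).

**Step 2: the center contributes little.** Put $m=0$ if $\chi\le0$ and $m=n$ if $\chi>0$. By (1), the point $x=\gamma(0)$ satisfies
$$\|Df^{j-m}|_{E^c(f^mx)}\|\le e^{2\varepsilon n}\qquad(0\le j\le n).$$

Let $J$ be a center arc of length at most $\eta e^{-3\varepsilon n}$ containing $f^m\beta(\sigma_\gamma)$. Then $f^{j-m}J$ has length at most $\eta$ for $0\le j\le n$. This follows by induction on $|j-m|$: by (4), the preceding images lie within $(2C+1)\eta<r$ of the corresponding iterates of $x$, so the derivative of $f^{j-m}$ along $J$ is at most $e^{3\varepsilon n}$.

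Divide $[-C\eta,C\eta]$ into at most $(2C+1)e^{3\varepsilon n}$ intervals of length at most $\eta e^{-3\varepsilon n}$. If the numbers $F^m_\beta\sigma_\gamma$ for two curves in the class lie in the same interval, their base points are at $d_n$-distance at most $(4C+1)\eta<r$.

Thus the base points of $A$ are covered by at most $C_1(2C+1)Ne^{3\varepsilon n}$ balls $B_n(x,r)$ with $x\in X_n$. By (1),
$$q/2\le C_1(2C+1)\,N\,e^{-n(H-4\varepsilon)}.$$
Since $\alpha<H-4\varepsilon$, this proves the lemma. ∎

**Proposition 3.** *Let $R>0$ and $\emptyset\ne K\subset U\subset M$, with $K$ compact and $U$ open. Let $A_n(z,L)$ be the compact set of $\gamma\in\mathcal C$ for which some $t$ satisfies*
$$|t|\le L,\qquad|F^n_\gamma t|\le L,\qquad W^u_R(z)\cap W^s_L(\gamma(t))\ne\emptyset,\qquad f^n\gamma(t)\in K .$$
*Suppose that for each $z\in\overline U$ there is $L$ with $\limsup_n\hat\mu(A_n(z,L))>0$. Then $h_*(f)\ge h_\mu(f)$.*

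*Proof.* The $f^n$-images of the intersection points lie within $\lambda^nL$ of $K$, and hence in $U$ for large $n$. By Lemma 2, the hypothesis of Lemma 1 holds for every $0<\alpha<h_\mu(f)$. ∎

## 4. Escape along center curves

On measurable functions $\psi:\mathcal C\to\mathbb R$, taken modulo $\hat\mu$-null sets, define the graph transform by
$$(\Phi\psi)(\gamma_1)=F^1_\gamma\psi(\gamma).$$
It is an order-preserving bijection that fixes $0$. The functions $\Phi^n\psi$ and $\gamma\mapsto F^n_\gamma\psi(\gamma)$ have the same distribution.

Say that $f$ *escapes to the right* if $\Phi^n\psi\to+\infty$ in measure for some $\psi$. Escape to the left is defined with $-\infty$. Escape for $f^{-1}$ is defined using $\Phi^{-1}$.

**Lemma 4.**

(a) *Suppose that $f$ does not escape to the right. For every $T>0$ and every set $A$ of positive measure, there is $L$ such that*
$$\limsup_n\hat\mu\{\gamma\in A:F^n_\gamma T\le L\}>0.$$

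(b) *Suppose that $f$ escapes to the right. Then there is an invariant graph $b\ge0$ such that, in measure,*
$$\Phi^n(b+\varepsilon)\to+\infty\ \text{ for every }\varepsilon>0,\qquad\Phi^{-n}\psi\to b\ \text{ for every }\psi\ge b.$$
*In particular, $f^{-1}$ does not escape to the right.*

*Proof.* (a) Otherwise $F^n_\gamma T\to+\infty$ in measure on $A$. By ergodicity, almost every $\gamma$ has a first entry time $k(\gamma)\ge0$ into $A$. Put $\psi(\gamma)=(F_\gamma^{k(\gamma)})^{-1}T$. On each set $\{k(\gamma)=k\}$ we have $F^n_\gamma\psi(\gamma)=F^{n-k}_{\gamma_k}T\to+\infty$ in measure. So $f$ escapes to the right, a contradiction.

(b) Let $\mathcal E$ be the family of functions $\psi$ with $\Phi^n\psi\to+\infty$ in measure. Its members are positive, it is closed under finite minima, and $\Phi\mathcal E=\mathcal E$. Its essential infimum $b$ is therefore a nonnegative invariant graph, and $b$ is the limit of a decreasing sequence $\psi_k\in\mathcal E$. For every $L$,
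$$\hat\mu\{\Phi^n(b+\varepsilon)\le L\}\le\hat\mu\{\psi_k>b+\varepsilon\}+\hat\mu\{\Phi^n\psi_k\le L\}.$$
Letting $n\to\infty$ and then $k\to\infty$ shows that $b+\varepsilon\in\mathcal E$.

Finally, if $\psi\ge b$, then $\Phi^{-n}\psi\ge b$ and
$$\hat\mu\{\Phi^{-n}\psi>b+\varepsilon\}=\hat\mu\{\psi>\Phi^n(b+\varepsilon)\}\to0 .\qquad∎$$

## 5. Proof of Theorem C

Assume that $h_\mu(f)>h_*(f)$. Both quantities are unchanged when $f$ is replaced by $f^{-1}$. Hence the hypothesis of Proposition 3 can hold neither for $f$ nor for $f^{-1}$.

### 5.1. The two thresholds

Suppose that $f$ escapes on neither side. Let $K$ be the closure of $\bigcup_{\gamma\in\operatorname{supp}\hat\mu}\gamma(\mathbb R)$, which is an invariant set. Let $U$ be its open $\rho$-neighborhood.

Given $z\in\overline U$, there are $t_0$ and a set $A$ of positive measure such that $d(z,\gamma(t_0))<2\rho$ for $\gamma\in A$. The parameters $t_\gamma=\tau(z;\gamma,t_0)$ are bounded. After shrinking $A$ they have a common sign, say $0\le t_\gamma\le T$. Then $0\le F^n_\gamma t_\gamma\le F^n_\gamma T$, and Lemma 4(a) verifies the hypothesis of Proposition 3 with $R=\rho_0$. For the other sign, use the left-hand version of Lemma 4(a). This is a contradiction.

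So $f$ escapes on some side, and after reversal we may assume it is the right. The same argument shows that $f^{-1}$ escapes on some side. By Lemma 4(b), that side is the left. Applying Lemma 4(b) to both maps gives invariant graphs $a\le0\le b$ satisfying (i). It also gives, in measure,
$$\Phi^n\psi\to a\ \text{ for }\psi\le a,\qquad\Phi^{-n}\psi\to b\ \text{ for }\psi\ge b. \tag{6}$$

Choose an invariant Borel set $\mathcal G$ of full measure on which the graph identities for $a$ and $b$ hold, and such that every $\gamma\in\mathcal G$ has the following properties.

* **(G1)** The triple $(\gamma,a(\gamma),b(\gamma))$ lies in the support of its distribution in $\mathcal C\times\mathbb R^2$.
* **(G2)** For all $t<a(\gamma)$ and $t'>b(\gamma)$,
$$\liminf_{n\to\infty}\operatorname{length}f^n(\gamma[t,a])=0,\qquad\liminf_{n\to\infty}\operatorname{length}f^{-n}(\gamma[b,t'])=0 .$$

Property (G2) holds almost everywhere by (6), applied to $a-k$ and $b+k$ for $k\in\mathbb N$. If $Df$ preserves an orientation of $E^c$, we also require all curves of $\mathcal G$ to have the same orientation. This is possible by ergodicity.

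The situation is now *symmetric*: replacing $f$ by $f^{-1}$ and reversing all curves exchanges $s$ with $u$, the two thresholds, and $\mathcal S$ with $\mathcal U$.

### 5.2. Good points

Call $z\in M$ *$R$-good* if, for a positive-measure set of curves $\gamma$, the disc $W^u_R(z)$ meets $W^s(\gamma(t))$ for some $t\le b(\gamma)$. From (L4) and (G1) we obtain:

> $(*)$ If $W^u_R(z)$ meets $W^s(\gamma(t))$ for a single $\gamma\in\mathcal G$ and some $t<b(\gamma)$, then every point near $z$ is $(R+1)$-good.

**Lemma 5.** *Let $\beta\in\mathcal G$ and $R>0$. No neighborhood of $p=\beta(b(\beta))$ consists entirely of $R$-good points.*

*Proof.* Suppose that all points of $\overline B(p,3\varepsilon)$ are $R$-good. We may assume that $\varepsilon<\rho$ and $R\ge\rho_0+1$. Put
$$K_0=\overline{\bigcup_{\gamma\in\mathcal G}\gamma(-\infty,b-\varepsilon]},\qquad K=K_0\cup\overline B(p,2\varepsilon),$$
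$$U=\{z:d(z,K_0)<\varepsilon/(4C)\}\cup B(p,3\varepsilon).$$

A point within $\varepsilon/(4C)$ of $K_0$ is within $\varepsilon/(2C)$ of some $\gamma(t)$ with $\gamma\in\mathcal G$ and $t\le b-\varepsilon$. By (L1), its connection has parameter at most $b-\varepsilon/2$. By $(*)$, every point of $\overline U$ is therefore $R$-good.

Fix $z\in\overline U$. There are $T>0$ and a set $A\subset\mathcal G$ of positive measure such that each $\gamma\in A$ has a parameter $t_\gamma$ with
$$W^u_R(z)\cap W^s_T(\gamma(t_\gamma))\ne\emptyset,\qquad|t_\gamma|\le T,\qquad t_\gamma\le b(\gamma).$$
Since $a\le0$,
$$F^n_\gamma(a-T)\le F^n_\gamma t_\gamma\le b(\gamma_n). \tag{7}$$

The set $Q=\{\gamma\in\mathcal G:d(\gamma(b),p)<\varepsilon\}$ has positive measure by (G1). If $\gamma\in A\cap\hat f^{-n}Q$, then $f^n\gamma(t_\gamma)\in\gamma_n(-\infty,b(\gamma_n)]\subset K$. By ergodicity,
$$\limsup_n\hat\mu(A\cap\hat f^{-n}Q)\ge q:=\hat\mu(A)\hat\mu(Q)>0.$$

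By (6), there is $L\ge T$ such that, for all large $n$, both outer terms of (7) lie in $[-L,L]$ outside a set of measure $q/2$. Hence $\limsup_n\hat\mu(A_n(z,L))\ge q/2$. This verifies the hypothesis of Proposition 3, a contradiction. ∎

The symmetric versions of $(*)$ and Lemma 5 give
$$W^s(\beta(a(\beta)))\cap\mathcal U=\emptyset\qquad\text{for every }\beta\in\mathcal G. \tag{8}$$

Put $\delta=\rho/(40C^2)$. Call $\gamma\in\mathcal G$ *covered* if, for every $z\in M$,
$$d(z,\gamma(b))\le\delta\ \text{ and }\ \tau(z;\gamma,b)>b\quad\Longrightarrow\quad W^u_{\rho_0}(z)\cap\mathcal S\ne\emptyset .$$

**Lemma 6.** *It is impossible that almost every curve is covered.*

*Proof.* Suppose that almost every curve is covered. Take $p=\beta(b(\beta))$ with $\beta\in\mathcal G$. The set $Q=\{\gamma\in\mathcal G:d(\gamma(b),p)<\delta/2\}$ has positive measure.

Let $z\in B(p,\delta/2)$. If $\tau(z;\gamma,b)\le b$ for almost every $\gamma\in Q$, then $z$ is $\rho_0$-good. Otherwise $\tau(z;\gamma,b)>b$ for some covered $\gamma\in Q$. Then $W^u_{\rho_0}(z)$ meets $\mathcal S$, and $z$ is $(\rho_0+1)$-good by $(*)$. So the whole ball is $(\rho_0+1)$-good, contradicting Lemma 5. ∎

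### 5.3. Center curves inside $\mathcal S$

Strong leaves are simply connected. A unit center vector therefore extends uniquely to a continuous unit section of $E^c$ along its stable leaf, and also along its unstable leaf. We call this *transport*. It commutes with the normalized action of $Df$.

**Lemma 7.** *Let $\beta\in\mathcal G$, $t<a(\beta)$ and $y\in W^s(\beta(t))$. There are $c\in\mathcal C$ and $\ell>0$ such that $c(0)=y$, the vector $\dot c(0)$ is the stable transport of $\dot\beta(t)$, and*
$$c[0,\ell)\subset\mathcal S,\qquad W^s(c(\ell))\cap\mathcal U=\emptyset .$$

We call $(c,\ell)$ a *continuation* of $y$.

*Proof.* The statement is invariant under iteration. By (G2), we may therefore assume that $a-t$ and $d_s(y,\beta(t))$ are both less than $\rho/(10C)$.

Apply Peano's theorem inside the center-stable plaque of $\beta$ around $\beta(t)$. It gives a center arc $c[0,\rho]$ in the plaque with the required initial vector. The size bound in (L1) prevents the arc from reaching the boundary of the plaque. Extend the arc to an element of $\mathcal C$.

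For $0\le\theta\le\rho$ we have $c(\theta)\in W^s(\beta(\tau(\theta)))$, where $\tau(\theta)=\tau(c(\theta);\beta,t)$. By (L2), $\tau$ increases strictly from $t$ to a value greater than $a$. Choose $\ell$ with $\tau(\ell)=a$, and apply (8). ∎

A *return* is an intersection
$$y\in W^u(\gamma(t))\cap W^s(\beta(t')),\qquad\gamma,\beta\in\mathcal G,\quad t>b(\gamma),\quad t'<a(\beta).$$
It is *positive* if the transports of $\dot\gamma(t)$ and $\dot\beta(t')$ agree at $y$. Positivity is preserved by iteration and by the deformations in (L4) and its dual.

**Lemma 8.** *There are no positive returns.*

*Proof.* Suppose that one exists. We show that almost every curve is covered, contradicting Lemma 6.

By the dual of (L4) and by (G1), there is $T$ such that a positive-measure set of curves $\gamma$ have a positive return with
$$b(\gamma)<t<b(\gamma)+T,\qquad d_u(y,\gamma(t))<T. \tag{9}$$
Let $\zeta>0$. Taking finitely many iterates of this set and enlarging $T$, we obtain by ergodicity such a set $A$ with $\hat\mu(A)>1-\zeta$.

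Fix $\varepsilon>0$. For large $n$ we have $\lambda^nT<\varepsilon$, and by (i) the conditions
$$\gamma_n\in A,\qquad F^n_\gamma(b+\varepsilon)>b(\gamma_n)+T$$
hold on a set of measure greater than $1-2\zeta$. For these curves, pulling back the return of $\gamma_n$ gives a positive return of $\gamma$ satisfying (9) with $\varepsilon$ in place of $T$.

Since $\zeta$ and $\varepsilon$ are arbitrary, almost every $\gamma$ has positive returns $y_k\in W^u(\gamma(t_k))$ with
$$t_k>b,\qquad t_k\to b,\qquad d_u(y_k,\gamma(t_k))\to0 .$$

Fix such a $\gamma$, and let $(c_k,\ell_k)$ be the corresponding continuations of $y_k$. Positivity gives $\dot c_k(0)\to\dot\gamma(b)$. For large $k$, the dual of (L2) shows that $\theta\mapsto\tau^*(c_k(\theta);\gamma,b)$ is increasing on $[0,\rho]$. Its initial value is $t_k>b$. Hence $W^s(c_k(\theta))$ meets $\mathcal U$ for every $\theta\in[0,\rho]$, which forces $\ell_k>\rho$.

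Now suppose that $d(z,\gamma(b))\le\delta$ and $\tau(z;\gamma,b)>b$. By (L3) and (L1), for large $k$,
$$0<\tau(z;c_k,0)\le2C\delta<\ell_k .$$
So $W^u_{\rho_0}(z)$ meets the stable leaf of a point of $c_k[0,\ell_k)$. That leaf lies in $\mathcal S$, and thus $\gamma$ is covered. ∎

If $Df$ preserves an orientation of $E^c$, every return is positive, by the choice of $\mathcal G$. This proves (iii). The last lemma makes no orientability assumption.

**Lemma 9.** *If $\gamma\in\mathcal G$ and $\gamma(b,\infty)\subset\overline{\mathcal S}$, then $\gamma$ is covered.*

*Proof.* Suppose that $d(z,\gamma(b))\le\delta$ and $t:=\tau(z;\gamma,b)>b$. Put $t_k=t+1/k$. For large $k$,
$$d(z,\gamma(t_k))\le\rho/(10C),\qquad\tau(z;\gamma,t_k)=t<t_k .$$

Choose $y_k\in\mathcal S$ within $1/k$ of $\gamma(t_k)$, with a continuation $(c_k,\ell_k)$. If $y_k$ is close enough to $\gamma(t_k)$, the dual of (L1) produces a return on its local stable leaf. By Lemma 8 this return is not positive, so $\dot c_k(0)$ is aligned with $-\dot\gamma(t_k)$. Taking $y_k$ closer still, we can apply (L3) to the reversal of $\gamma$ and obtain
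$$\theta_k:=\tau(z;c_k,0)>0 .$$

Every limit $c$ of the curves $c_k$ has $c(0)=\gamma(t)$, and hence $\tau(z;c,0)=0$. Thus $\theta_k\to0$.

On the other hand, the stable leaf of every point near $\gamma(t)$ meets $\mathcal U$, whereas that of $c_k(\ell_k)$ does not. Hence $\liminf\ell_k>0$. For large $k$ we get $0<\theta_k<\ell_k$, so $W^u_{\rho_0}(z)$ meets $\mathcal S$. ∎

The set $\{\gamma\in\mathcal G:\gamma(b,\infty)\subset\overline{\mathcal S}\}$ is measurable and invariant. By Lemmas 6 and 9 it does not have full measure, so by ergodicity it is null. This is the first assertion of (ii), and the second follows by symmetry. Theorem C is proved. ∎

## 6. Consequences

**Proof of Theorem A.** Entropy is $C^1$ upper semicontinuous away from homoclinic tangencies [LVY], and in particular on $\mathrm{PH}_1(M)$. So if $h$ is discontinuous at $f$, then $h_*(f)<h(f)$. The variational principle gives an ergodic measure to which Theorem C applies. We derive a contradiction in each case.

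1. By (L1), the union of the unstable leaves through $\mathcal S$ has nonempty interior. By transitivity, it contains a point whose $\alpha$-limit set is $M$. That point is backward asymptotic to a point of $\mathcal S$. Since $\mathcal S$ is invariant, it is dense, contradicting (ii).

2. The set $\mathcal U$ contains the orbit of an unstable leaf, and $\mathcal S$ contains the orbit of a stable leaf. One of them is dense, contradicting (ii).

In cases 3 and 4, the arclength parametrizations of the center leaves form a compact invariant subset of $\mathcal C$ that projects onto $M$. Choose the lift $\hat\mu$ on this subset.

3. By (i), the lengths of $f^n(\gamma[0,b+1])$ tend to infinity almost everywhere along a subsequence. This contradicts the hypothesis.

4. The closure of each half-leaf contains the whole leaf. This is clear for compact leaves. For a minimal foliation, the limit set of a half-leaf is nonempty, closed and saturated, so it is $M$. In both cases $\gamma(b,\infty)\subset\overline{\gamma(-\infty,a)}\subset\overline{\mathcal S}$ for almost every $\gamma$, contradicting (ii). ∎

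**Proof of Corollary B.** An accessible partially hyperbolic diffeomorphism with no wandering points is transitive [Br], so Theorem A(1) applies.

Now let $\dim M=3$. We may pass to iterates and to lifts to finite covers. These operations preserve the absence of wandering points, and continuity of entropy at the resulting map implies continuity at $f$.

If $\pi_1(M)$ is not virtually solvable, then $f$, being chain recurrent, is a collapsed Anosov flow [FP2, Theorem A]. A non-wandering collapsed Anosov flow on such a manifold is accessible [FP1, Theorem A].

Suppose that $\pi_1(M)$ is virtually solvable. There is no periodic torus tangent to $E^s\oplus E^c$ or $E^c\oplus E^u$, since it would be a proper repeller or attractor. By [HP1, HP2], up to an iterate and a finite cover, $f$ is then either a discretized suspension Anosov flow or leaf conjugate to an automorphism of a torus or nilmanifold. In the first case Theorem A(3) applies. In the second, the center foliation is minimal or has only compact leaves, and Theorem A(4) applies. ∎

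**Remark (two-dimensional center).** Lemma 1 holds for any center dimension. If $W^u$ carries a unique non-trivial homology, then all unstable discs have the same volume growth $\chi_u(f)$ [HSX, Proposition 2.4]. Lemma 1 with $U=M$ then gives $h_*(f)\ge\chi_u(f)$, and the same argument applies to $W^s$. In the continuity proof of [HSX, §3], stability of the homologies is used only to obtain these two inequalities. Their $C^\infty$ continuity theorem for $\dim E^c\le2$ therefore remains true with the word "stably" deleted.
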